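\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\bA}{\mathbf{A}}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\SL}{SL}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title[The binary quadratic Titchmarsh divisor problem]{The full main term in the binary quadratic Titchmarsh divisor problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We evaluate $\sum_{p^2+q^2\le N}\tau(p^2+q^2+1)$, over primes $p,q$, with an error $O(N(\log N)^{-A})$ for every $A$, and with a power saving if the Dirichlet $L$-functions have a zero-free strip. The result is uniform in the shift. It rests on an unconditional power saving for sums in which the primes are replaced by two arbitrary sequences.
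\end{abstract}
\maketitle

\section{Introduction}
Write $\tau(n)$ for the number of positive divisors of $n\ne0$, and put $\tau(0)=0$. The leading term of $\sum_{p\le x}\tau(p-1)$ was found by Titchmarsh \cite{Tit} under the Generalized Riemann Hypothesis (GRH) and by Linnik \cite{Lin} unconditionally. For that purpose an upper bound for the contribution of the divisors near $\sqrt x$ is enough. Bombieri, Friedlander and Iwaniec \cite{BFI} and Fouvry \cite{Fou} evaluated this contribution, and so obtained the full main term with an error $O(x(\log x)^{-A})$. Drappeau \cite{Dra} showed that GRH yields a power saving, and Assing, Blomer and Li \cite{ABL} obtained uniformity in the shift.

Li \cite{Li} introduced a binary quadratic version of the problem and proved that
\begin{equation}\label{li}
\sum_{p^2+q^2\le N}\tau(p^2+q^2+1)=c_1\frac N{\log N}+O\left(\frac{N(\log\log N)^2}{(\log N)^2}\right).
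\end{equation}
In that work the divisors near $\sqrt N$ are bounded by a sieve, and the error exceeds the second main term. We know of no later improvement. Here we prove the analogues of the theorems of \cite{BFI,Fou,Dra} for this sum.

For an integer $a$ put
\[
\varrho_a(d)=\frac{\#\{u,v\in(\ZZ/d\ZZ)^*:u^2+v^2+a=0\}}{\varphi(d)^2},\qquad
\fS_a(s)=\frac1{\zeta(1+s)}\sum_{d\ge1}\frac{\varrho_a(d)}{d^s}.
\]
If $a\ne0$, then $\fS_a$ is holomorphic near $s=0$ (see Lemma \ref{mean}). Let
\[
J(t)=\iint_{\substack{x_1,x_2\ge2\\x_1^2+x_2^2\le t}}\frac{dx_1\,dx_2}{\log x_1\log x_2}.
\]
We denote by (H) the following weak form of GRH: there is a $\vartheta<1$ such that no Dirichlet $L$-function vanishes in $\Re s>\vartheta$.

\begin{theorem}\label{main}
Let $A>0$ and $N\ge2$. Uniformly for integers $0<|a|\le N$,
\begin{multline*}
\sum_{p^2+q^2\le N}\tau(p^2+q^2+a)\\
=\int_0^N\Big(\fS_a(0)\big(\log|t+a|+2\gamma\big)+2\fS_a'(0)\Big)\,dJ(t)+O_A\left(\frac N{(\log N)^A}\right).
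\end{multline*}
Under \textup{(H)} the error term is $O(N^{1-c})$ for some $c=c(\vartheta)>0$.
\end{theorem}

\begin{corollary}\label{cor}
There are constants $c_j$ such that, for every $k\ge1$,
\[
\sum_{p^2+q^2\le N}\tau(p^2+q^2+1)=\sum_{j=1}^k\frac{c_jN}{(\log N)^j}+O_k\left(\frac N{(\log N)^{k+1}}\right).
\]
Here $c_1=\pi\fS_1(0)$ and $c_2=\pi(1+2\gamma+4\log2)\fS_1(0)+2\pi\fS_1'(0)$, where
\[
\fS_1(s)=(1-2^{-1-s})\prod_{p>2}\left(1-\frac{1+3p\left(\frac{-1}p\right)}{(p-1)^2p^{1+s}}\right).
\]
\end{corollary}

The constant printed in the arXiv version of \cite{Li} is $c_1/2$, because the factor $2$ in the definition of $M_1$ is dropped at the end of Section 4 there.

The divisors near $\sqrt N$ are handled by the next theorem, which is unconditional and does not involve primes.

\begin{theorem}\label{bilinear}
There are absolute constants $B,\delta>0$ with the following property. Let $2\le Q\le X$, let $a\ne0$ be an integer, and let $\psi:\ZZ\to[-1,1]$ have period $4$. Let $W(s,t)$ be a smooth real function supported on $1/Q\le s,|t|\le Q$, whose derivatives of order $j$ are $O_j(Q^{j+1})$ for all $j\ge0$. Suppose that
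\begin{equation}\label{zero}
\int_0^\infty W(s,t/s)\,\frac{ds}s=0\qquad\text{for all }t\in\RR.
\end{equation}
Then, for all complex sequences $\alpha,\beta$,
\[
\sum_{1\le m,n\le X}\alpha_m\beta_n\sum_{dl=m^2+n^2+a}\psi(d)\,W\left(\frac dX,\frac lX\right)\ll Q^BX^{1-\delta}\|\alpha\|\,\|\beta\|.
\]
\end{theorem}

The divisor bound gives this with $X^{1+\epsilon}$ in place of $X^{1-\delta}$. Our proof gives $\delta=10^{-9}$, which we have not tried to optimize.

Theorem \ref{bilinear} also applies to the equation $N=p^2+q^2+x^2+y^2$. Plaksin \cite{Pla} counted its solutions asymptotically, saving a small power of $\log N$; see \cite{Sun} for the independent work of Shields. Recently Sun \cite{Sun} found solutions with $x,y$ almost prime, and Green and Peluse \cite{GP} found solutions with $x,y$ prime. Neither paper gives an asymptotic formula for the number of all solutions. Let $\chi$ be the non-principal character modulo $4$, and put
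\[
\fT_a=\prod_{p>2}\Big(1+\chi(p)\Big(\varrho_a(p)-\frac1p\Big)\Big).
\]

\begin{theorem}\label{four}
Let $N\ge2$ be an integer. The number of solutions of $N=p^2+q^2+x^2+y^2$ in primes $p,q$ and integers $x,y$ is
\[
\pi\kappa_N\fT_{-N}J(N)+O_A\big(N(\log N)^{-A}\big).
\]
Here $\kappa_N=0$ for $N\equiv0,1,5$, $\kappa_N=1$ for $N\equiv2,6$, and $\kappa_N=2$ for $N\equiv3,4,7\pmod8$. Under \textup{(H)} the error term is $O(N^{1-c})$.
\end{theorem}

Throughout, $p,q,\ell$ are primes, $\gamma$ is Euler's constant, $e(x)=\exp(2\pi ix)$ and $\TT=\RR/\ZZ$. The number of representations of $n$ as a sum of two squares is $r(n)$. We set $\Li(x)=\int_2^xdt/\log t$ for $x\ge2$ and $\Li(x)=0$ otherwise. A sequence $\beta$ has Euclidean norm $\|\beta\|$ and Fourier transform $\widehat\beta(\theta)=\sum_n\beta_ne(-n\theta)$. The number $\epsilon>0$ is arbitrarily small and may change from line to line.

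\section{Outline of the proof}\label{outline}
Let $N$ be large, $X=\sqrt N$ and $Z=N^\eta$, where $\eta=\min(1/10,\delta/(6B+2))$. Fix a smooth function $V$ on $(0,\infty)$ with $V(t)+V(1/t)=1$ and $V(t)=0$ for $t\ge2$. Pairing each divisor with its complement gives
\[
\tau(h)=2\sum_{d\mid h}V\big(d/\sqrt{|h|}\big)\qquad(h\ne0).
\]
We shall replace $V$ by the shorter weight
\[
V_Z(t)=V(Zt)-ZtV'(Zt)\log Z.
\]
It equals $1$ for $t\le1/(2Z)$ and vanishes for $t\ge2/Z$, and
\begin{equation}\label{frullani}
\int_0^\infty(V-V_Z)(t)\,\frac{dt}t=\log Z-\log Z=0.
\end{equation}

Choose a smooth $F:\RR\to[0,1]$ with $F^{(j)}\ll_jZ^j$ as follows. The value $F(h/N)$ is $0$ unless $a\le h\le N+a$ and $|h|\ge N/Z$. It is $1$ on $[a,N+a]$ outside three intervals of length $O(N/Z)$. Writing $h=p^2+q^2+a$ and using $r(n),\tau(n)\ll n^\epsilon$, we obtain
\begin{equation}\label{split}
\sum_{p^2+q^2\le N}\tau(h)=M_1+M_2+O(N^{1+\epsilon}/Z),
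\end{equation}
where
\begin{align*}
M_1&=2\sum_{p,q\le X}F(h/N)\sum_{d\mid h}V_Z\big(d/\sqrt{|h|}\big),\\
M_2&=2\sum_{p,q\le X}F(h/N)\sum_{d\mid h}(V-V_Z)\big(d/\sqrt{|h|}\big).
\end{align*}

The moduli in $M_1$ are at most $3X/Z$, so the large sieve applies. We evaluate $M_1$ in Sections \ref{prelim} and \ref{secM1}, along the lines of \cite{Pla,Li}. For $M_2$ take
\begin{equation}\label{W}
W(s,t)=F(st)\,(V-V_Z)\big(\sqrt{s/|t|}\big)\qquad(s>0),
\end{equation}
extended by zero. On its support $\frac12Z^{-3/2}\le s,|t|\le3Z$, each differentiation costs $O(Z^{5/2})$, and \eqref{zero} follows from \eqref{frullani}. Theorem \ref{bilinear} with $Q=Z^3$ therefore gives
\begin{equation}\label{M2}
M_2\ll Z^{3B}X^{2-\delta}\ll N/Z.
\end{equation}

Theorem \ref{bilinear} is proved in Section \ref{secM2}. Applying Cauchy's inequality in $m$ and letting $m^2$ run over all integers would only recover the trivial bound. We gain by majorizing the squares with Heath-Brown's square sieve \cite{HB}. This leaves shifted convolution sums with shift $n^2-n'^2$, in which slightly more than square-root cancellation is needed. These sums are Fourier coefficients of automorphic functions, so Hecke operators separate the two factors of $(n+n')(n-n')$. Such multiplicativity in the shift is familiar from \cite{Mot,BH}.

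We arrive at a correlation along the four linear forms $n$, $n'$, $n\pm n'$, which is controlled by Gowers's $U^3$ norm \cite{Gow}. A $U^3$ norm, that of the primes, also appears in \cite{GP}. Ours is that of an automorphic function on a closed horocycle. We bound it with a power saving in Section \ref{secproof}, using mixing in the manner of Venkatesh \cite{Ven}.

\section{Preliminaries}\label{prelim}
In this section and the next, $\cR$ denotes a positive function of $N$ that is $O_A((\log N)^{-A})$ for every $A$, and is $O(N^{-c})$ for some $c>0$ under (H). It may change from line to line. Put $D=12X/Z$.

\begin{lemma}[Barban--Davenport--Halberstam]\label{bdh}
For $0\le x\le X$ let
\[
\cV(x,d)=\sum_{u\in(\ZZ/d\ZZ)^*}\left(\pi(x;d,u)-\frac{\Li(x)}{\varphi(d)}\right)^2.
\]
Then $\sum_{d\le D}\cV(x,d)\ll N\cR$.
\end{lemma}
\begin{proof}
We follow \cite[Chapter 29]{Dav}. Let $E(\chi')=\sum_{p\le x}\chi'(p)$, with $\Li(x)$ subtracted if $\chi'$ is principal. Use orthogonality, pass to primitive characters, and apply the large sieve to the conductors above $K$. The sum is then
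\[
\ll(\log N)^2\Big(K\max|E(\chi')|^2+N/K+DX\Big),
\]
where the maximum is over primitive $\chi'$ of conductor at most $K$. Unconditionally, take $K$ to be a power of $\log N$ and use the Siegel--Walfisz theorem. Under (H) the explicit formula gives $E(\chi')\ll X^{\vartheta+\epsilon}$, and we take $K=X^{1-\vartheta}$.
\end{proof}

\begin{lemma}\label{typeI}
Let $\Pi(t;d,b)$ count the pairs $(p,q)$ with $p^2+q^2\le t$ and $d\mid p^2+q^2+b$. For $0\le t\le N$,
\[
\sum_{d\le D}\max_b\big|\Pi(t;d,b)-\varrho_b(d)J(t)\big|\ll N\cR.
\]
\end{lemma}
\begin{proof}
First replace the quarter disc by a rectangle $p\le x_1$, $q\le x_2$ with $x_i\le X$, and $J(t)$ by $\Li(x_1)\Li(x_2)$. The pairs with $(pq,d)>1$ contribute $O(DX\log N)$ in all. Sort the others into classes $(u,v)$ modulo $d$. Each of $u,v$ determines the other up to $2\tau(d)$ choices, and trivially $\cV(x_i,d)\ll N/\varphi(d)$. By Cauchy's inequality, the error for the modulus $d$ is
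\[
\ll\tau(d)X\varphi(d)^{-1/2}\big(\cV(x_1,d)+\cV(x_2,d)\big)^{1/2}.
\]
This sums to $O(N\cR)$ by Cauchy's inequality and Lemma \ref{bdh}.

Cutting the quarter disc into $H$ vertical strips, we enclose it between two unions of $H$ rectangles whose areas differ by at most $N/H$. Since $\varrho_b(d)\le2\tau(d)/\varphi(d)$, the total error is $O(HN\cR+N(\log N)^2/H)$. Take $H=\lceil\cR^{-1/2}\rceil$.
\end{proof}

\begin{lemma}\label{mean}
For $0<|a|\le N$ and $x>0$,
\begin{align*}
\sum_{d\le x}\varrho_a(d)&=\fS_a(0)(\log x+\gamma)+\fS_a'(0)+O(N^\epsilon x^{-1/2}),\\
\sum_{d\le x}\chi(d)\varrho_a(d)&=\frac\pi4\fT_a+O(N^\epsilon x^{-1/2}).
\end{align*}
Moreover $\fS_a(0),\fS_a'(0),\fT_a\ll N^\epsilon$.
\end{lemma}
\begin{proof}
For odd $\ell$, the congruence $u^2+v^2+a\equiv0\pmod\ell$ has $\ell-2-\chi(\ell)-2\left(\frac{-a}\ell\right)$ solutions in units if $\ell\nmid a$, and $(\ell-1)(1+\chi(\ell))$ if $\ell\mid a$. By Hensel's lemma $\ell^j\varrho_a(\ell^j)$ is constant for $j\ge1$. For odd $u,v$ the sum $u^2+v^2$ is uniformly distributed on $2+8\ZZ_2$, so $2^j\varrho_a(2^j)$ is constant for $j\ge3$.

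Thus $d\varrho_a(d)=\sum_{k\mid d}\lambda(k)$, where $\lambda$ is multiplicative, vanishes on multiples of $16$ and of $\ell^2$ for odd $\ell$, and satisfies $\lambda(\ell)=\ell\varrho_a(\ell)-1\ll(a,\ell)/\ell$. It follows that
\[
\sum_k\frac{|\lambda(k)|}{k^{1/2}}\ll N^\epsilon,\qquad\fS_a(s)=\sum_k\frac{\lambda(k)}{k^{1+s}},\qquad\fT_a=\sum_k\frac{\chi(k)\lambda(k)}k.
\]
Now insert $\sum_{j\le z}1/j=\log z+\gamma+O(z^{-1/2})$ and $\sum_{j\le z}\chi(j)/j=\pi/4+O(z^{-1/2})$, valid for all $z>0$, with $z=x/k$.
\end{proof}

\begin{lemma}\label{riemann}
Let $w$ be a Schwartz function on $\RR$ with $\int w=0$, and let $\psi:\ZZ\to[-1,1]$ have period $4$. For every $z>0$,
\[
\Big|\sum_{k\in\ZZ}\psi(k)w(kz)\Big|\le4\int|w'|.
\]
\end{lemma}
\begin{proof}
On each class modulo $4$, the sum of $w(kz)$ differs from $(4z)^{-1}\int w$ by at most $\int|w'|$.
\end{proof}

\begin{lemma}\label{weil}
Let $R_c(h)$ be the Ramanujan sum. For $a\ne0$ and $C\ge2$,
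\[
\sum_{c\le C}\ \sup_{\substack{x_1,x_2\le C\\\theta_1,\theta_2\in\RR}}\Big|\sum_{m\le x_1}\sum_{n\le x_2}R_c(m^2+n^2+a)e(\theta_1m+\theta_2n)\Big|\ll C^{5/2}(C|a|)^\epsilon.
\]
\end{lemma}
\begin{proof}
Let $S(c)$ be the maximum over $b_1,b_2$ of
\[
\Big|\sum_{u,v\bmod c}R_c(u^2+v^2+a)\,e\Big(\frac{b_1u+b_2v}c\Big)\Big|.
\]
By Fourier inversion modulo $c$, the supremum is $O(c^{-2}S(c)C^2\log^2C)$. The function $S$ is multiplicative. Opening $R_c$ produces two Gauss sums, each of size at most $\sqrt{2c}$, so $S(c)\le2c^2$. If $c=\ell\nmid2a$, evaluating them gives
\[
\chi(\ell)\,\ell\sum_{x\in(\ZZ/\ell\ZZ)^*}e\Big(\frac{ax-\overline{4x}(b_1^2+b_2^2)}\ell\Big),
\]
so $S(\ell)\le2\ell^{3/2}$ by Weil's bound. Write $c=k_1k_2k_3$, where $k_2$ is the squarefull part of $c$, $k_3\mid2a$ and $(k_1,2a)=1$. Then $S(c)\ll c^{2+\epsilon}k_1^{-1/2}$. Finally,
\[
\sum_{c\le C}k_1^{-1/2}\ll\tau(2a)\sum_{k_2\le C}(C/k_2)^{1/2}\ll\tau(2a)C^{1/2}\log C.\qedhere
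\]
\end{proof}

\section{Evaluation of $M_1$}\label{secM1}
We deduce the other results from Theorem \ref{bilinear}.

\begin{proof}[Proof of Theorem \ref{main}]
Put $w_d(t)=F((t+a)/N)V_Z(d/\sqrt{|t+a|})$, so that
\[
M_1=2\sum_{d\le D}\int_0^Nw_d(t)\,d\Pi(t;d,a).
\]
The functions $w_d$ vanish at $0$ and $N$, and the functions $|w_d'|$ have a common majorant with integral $O(\log^2N)$. Partial summation and Lemma \ref{typeI} give
\[
M_1=\int_0^N2\sum_d\varrho_a(d)w_d(t)\,dJ(t)+O(N\cR).
\]
We have $\int V_Z'(s)\,ds=-1$. The symmetry of $V$ gives $\int V'(s)\log s\,ds=0$, and by \eqref{frullani} the same holds for $V_Z$. Hence Lemma \ref{mean} and partial summation show, for $x=\sqrt{|t+a|}\ge X/\sqrt Z$, that
\[
2\sum_d\varrho_a(d)V_Z(d/x)=\fS_a(0)(2\log x+2\gamma)+2\fS_a'(0)+O\big(N^\epsilon(Z/x)^{1/2}\big).
\]
The error is $O(1/Z)$. Since $J'\ll1$, removing $F$ from the integral costs $O(N^{1+\epsilon}/Z)$. The theorem now follows from \eqref{split} and \eqref{M2}.
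\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The formula for $\fS_1$ follows from the proof of Lemma \ref{mean}. Write the main term as a double integral, put $x_i=X\xi_i$, and discard the part with $\min\xi_i<N^{-1/4}$ at a cost of $O(N^{3/4}\log N)$. Then expand
\[
\frac1{\log x_i}=\frac2{\log N}\left(1+\frac{2\log\xi_i}{\log N}\right)^{-1}.
\]
The unit quarter disc has area $\pi/4$, and on it $\log(\xi_1^2+\xi_2^2)$ and $\log\xi_i$ have means $-1$ and $-\frac12-\log2$. This gives $c_1$ and $c_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{four}]
Take $a=-N$ and $h=p^2+q^2-N$, insert $F(h/N)$ as before, and use
\[
r(|h|)=4\sum_{dl=|h|}\chi(d)\Big\{V\big(d/\sqrt{|h|}\big)+V\big(l/\sqrt{|h|}\big)\Big\}.
\]
Apply Theorem \ref{bilinear} with $\psi=\chi$, to the weight \eqref{W} and to its analogue with $\sqrt{|t|/s}$. This replaces $V$ by $V_Z$ in both terms, with an error $O(N/Z)$. By Lemmas \ref{typeI} and \ref{mean}, the first term then contributes $\pi\fT_{-N}J(N)+O(N\cR)$.

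In the second term, $1_{l\mid h}\chi(|h|/l)$ is the difference of the indicator functions of $|h|\equiv\pm l\pmod{4l}$, and $4l\le D$. So Lemma \ref{typeI} applies again. For $l=2^jl'$ with $l'$ odd, the resulting density is $\omega_j\chi(l')\varrho_{-N}(l')$, where $\omega_j$ is the mean of $1_{2^j\mid z}\chi(z/2^j)$ over $z\in N-2+8\ZZ_2$. We have $\omega_j=0$ for $j\ge2$, so the second term contributes $\pi(\omega_0+\omega_1)\fT_{-N}J(N)+O(N\cR)$. Checking the classes modulo $8$ gives $1+\omega_0+\omega_1=\kappa_N$.
\end{proof}

\section{Estimation of $M_2$}\label{secM2}
It remains to prove Theorem \ref{bilinear}. We may assume that $X$ is large, and that $|a|\le3Q^2X^2$, since otherwise the sum is empty.

Let $G=\SL_2(\RR)$. A real matrix of positive determinant is identified with its positive multiple in $G$. Put
\[
g_{x,y}=\begin{pmatrix}y^{1/2}&xy^{-1/2}\\0&y^{-1/2}\end{pmatrix}.
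\]
Let $\mathcal D$ run over the monomials in a fixed basis of left-invariant vector fields on $G$, and put $\cS_k(\Psi)=\max_{\deg\mathcal D\le k}\sup|\mathcal D\Psi|$. A \emph{function of level $M$} is a smooth function on $\Gamma_1(M)\backslash G$ for which every $\cS_k$ is finite. Its Fourier coefficients are
\[
\widehat\Psi(h;y)=\int_0^1\Psi(g_{x,y})e(-hx)\,dx.
\]
Conjugation by $g_{b/k,1}$ maps $\Gamma_1(Mk^2)$ into $\Gamma_1(M)$. Thus, if $\Psi$ has level $M$, then $g\mapsto\Psi(g_{b/k,1}g)$ has level $Mk^2$, and it has the same norms $\cS_j$. We set
\[
f(h)=\frac1X\sum_{dl=h}\psi(d)W\left(\frac dX,\frac lX\right).
\]

\begin{lemma}\label{theta}
There is a function $\phi$ of level $4$ with $\cS_4(\phi)\ll Q^{O(1)}$ and $\widehat\phi(h;X^{-2})=f(h)$ for all $h\in\ZZ$.
\end{lemma}
\begin{proof}
Put $w(s,z)=\int W(s,t)e(zt)\,dt$ and
\[
\phi(g)=\sum_{(d,k)\in\ZZ^2}\psi(d)\,w\big((d,k)g\big).
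\]
This is invariant under $\Gamma_1(4)$. Poisson summation in $k$ gives
\[
\phi(g_{x,y})=\sqrt y\sum_{d,l}\psi(d)W(d\sqrt y,l\sqrt y)e(dlx),
\]
which proves the claim about the coefficients.

The integral of $w$ along every line through the origin vanishes. Indeed $w(0,z)=0$, and $\int w(s,sz)\,ds=0$ by \eqref{zero}. Each $\mathcal D\phi$ is a series of the same shape, with $w$ replaced by the derivative of $g\mapsto w(\,\cdot\,g)$ at the identity. That function also has vanishing line integrals and Schwartz seminorms $O(Q^{O(1)})$. It therefore suffices to bound $\phi$ using these two properties.

Take a reduced basis $\mathbf b_1,\mathbf b_2$ of $\ZZ^2g$. Then $z=|\mathbf b_1|\ll1$ and $|j\mathbf b_1+k\mathbf b_2|\asymp|j|z+|k|/z$. The vectors with $k\ne0$ contribute
\[
\ll Q^{O(1)}\sum_{k\ne0}\sum_j(|j|z+|k|/z)^{-3}\ll Q^{O(1)}.
\]
The multiples of $\mathbf b_1$ contribute $O(Q^{O(1)})$ by Lemma \ref{riemann}.
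\end{proof}

For a nonzero sequence $\beta$ supported on $[1,X]$ put
\[
\Delta(\beta)=\frac{\sup_\theta|\widehat\beta(\theta)|}{X^{1/2}\|\beta\|}\le1.
\]
The following lemma is the main step. We prove it in Section \ref{secproof}.

\begin{lemma}\label{key}
Let $\Phi$ have level $M\le X$, and let $\beta\ne0$ and $\beta'$ be supported on $[1,X]$. Then
\[
\sum_{n\ne n'}\beta_n\beta'_{n'}\widehat\Phi(n^2-n'^2;X^{-2})\ll X^\epsilon M^4\cS_4(\Phi)\big(\Delta(\beta)^{1/6}+X^{-10^{-4}}\big)\|\beta\|\,\|\beta'\|.
\]
\end{lemma}

Let $\bA$ be the real symmetric matrix $(f(m^2+n^2+a))_{1\le m,n\le X}$. For the rest of this section we write $\preccurlyeq$ for $\ll Q^{O(1)}X^\epsilon$.

\begin{lemma}\label{sieve}
For $\beta\ne0$ we have $\|\bA\beta\|\preccurlyeq\big(\Delta(\beta)^{1/216}+X^{-10^{-6}}\big)\|\beta\|$.
\end{lemma}
\begin{proof}
Put $P=4(\Delta(\beta)^{1/6}+X^{-10^{-4}})^{-1/18}$, and let $\mathcal P$ be the set of primes in $(P,2P]$. Let $\varepsilon_\ell(j)=1$ if $j$ is a square modulo $\ell$, zero included, and $\varepsilon_\ell(j)=-1$ otherwise. The weight
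\[
\nu(j)=\Big(\frac1{|\mathcal P|}\sum_{\ell\in\mathcal P}\varepsilon_\ell(j)\Big)^2
\]
is nonnegative and equals $1$ on the squares. Hence
\[
\|\bA\beta\|^2\le\sum_{n,n'}\beta_n\overline{\beta_{n'}}\sum_{j\in\ZZ}\nu(j)f(j+n^2+a)f(j+n'^2+a).
\]

The function $\varepsilon_\ell$ has mean $1/\ell$, so the sum of $\nu$ over an interval $I$ is $O(|I|(\log P)/P+P^2)$. Also $f\preccurlyeq1/X$, and $f$ is supported on $|h|\le Q^2X^2$. The terms $n=n'$ therefore contribute $\preccurlyeq\|\beta\|^2/P$.

In the other terms, expand each $\varepsilon_\ell\varepsilon_{\ell'}$ into the characters $e(\theta j)$ with $\theta=b/(\ell\ell')$. By Parseval's identity, the absolute values of the coefficients sum to at most $2P$. For each $\theta$,
\[
\sum_je(\theta j)f(j+n^2+a)f(j+n'^2+a)=e\big(-\theta(n'^2+a)\big)\,\widehat\Phi(n^2-n'^2;X^{-2}),
\]
where $\Phi(g)=\phi(g)\overline{\phi(g_{-\theta,1}g)}$. This function has level $4(\ell\ell')^2\ll P^4$, and $\cS_4(\Phi)\ll Q^{O(1)}$. We absorb the phase into $\beta'$ and apply Lemma \ref{key}. The terms $n\ne n'$ then contribute $\preccurlyeq P\cdot P^{16}\cdot P^{-18}\|\beta\|^2$. Thus $\|\bA\beta\|\preccurlyeq P^{-1/2}\|\beta\|$.
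\end{proof}

Let $\mathbf e_\theta=X^{-1/2}(e(n\theta))_{1\le n\le X}$. The next lemma is where $a\ne0$ is needed.

\begin{lemma}\label{phases}
For all $\theta,\theta'$ we have $\langle\bA\mathbf e_{\theta'},\mathbf e_\theta\rangle\preccurlyeq X^{-1/2}$.
\end{lemma}
\begin{proof}
Put $\omega(s,t)=W(s,t/s)/s$. From $1_{d\mid h}=d^{-1}\sum_{c\mid d}R_c(h)$ we obtain
\[
f(h)=X^{-2}\sum_{c\le QX}R_c(h)\,\omega_c(h/X^2),\qquad\omega_c(t)=\sum_{k\ge1}\psi(ck)\,\omega(ck/X,t).
\]
By \eqref{zero} and Lemma \ref{riemann}, the function $\omega_c$ and its first two derivatives are $O(Q^{O(1)})$. We remove it by partial summation in $m$ and $n$ and apply Lemma \ref{weil}. This gives the bound $\preccurlyeq X^{-3}X^{5/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bilinear}]
We use the dual function argument of additive combinatorics (see, for example, \cite{PP}). Let $\|\alpha\|\le1$, and suppose that $\beta=\bA\alpha\ne0$. Then
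\[
\|\beta\|^2=\langle\bA\beta,\alpha\rangle\le\|\bA\beta\|,\qquad\Delta(\beta)=\|\beta\|^{-1}\sup_\theta|\langle\bA\alpha,\mathbf e_\theta\rangle|.
\]
Applying Lemma \ref{sieve} and solving for $\|\beta\|$, we find
\begin{equation}\label{dual}
\|\bA\alpha\|\preccurlyeq\sup_\theta|\langle\bA\alpha,\mathbf e_\theta\rangle|^{1/217}+X^{-10^{-6}}.
\end{equation}
With $\alpha=\mathbf e_{\theta'}$, Lemma \ref{phases} now gives $\|\bA\mathbf e_{\theta'}\|\preccurlyeq X^{-10^{-6}}$. For general $\alpha$ we have $|\langle\bA\alpha,\mathbf e_\theta\rangle|\le\|\bA\mathbf e_\theta\|$, so a second use of \eqref{dual} gives $\|\bA\alpha\|\preccurlyeq X^{-10^{-6}/217}$. The theorem follows with $\delta=10^{-9}$.
\end{proof}

\section{Proof of Lemma \ref{key}}\label{secproof}
\subsection{Hecke operators and closed horocycles}
Integrals and $L^2$ norms of automorphic functions are taken with respect to the invariant probability measure. They do not depend on the level, and are unchanged under left translation by rational matrices. Put $\|\Psi\|_*^2=\sum_{\deg\mathcal D\le3}\|\mathcal D\Psi\|_2^2$ and
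\[
\hgt(g)=\max_{\mathbf v\in\ZZ^2\setminus\{0\}}|\mathbf vg|^{-2}\gg1.
\]
The set $\{\hgt>Y\}$ has measure $O(1/Y)$. If $\mathcal B$ is a fixed compact neighbourhood of the identity, then $g\mathcal B$ contains $O(\hgt(g))$ points of any $\SL_2(\ZZ)$-orbit. The index of $\Gamma_1(M)$ is at most $M^2$, so the Sobolev inequality on $g\mathcal B$ gives, for $\Psi$ of level $M$,
\begin{equation}\label{sobolev}
\mathcal D\Psi(g)\ll M\hgt(g)^{1/2}\|\Psi\|_*\qquad(\deg\mathcal D\le1).
\end{equation}

For $(c,M)=1$ choose $\sigma_c\in\SL_2(\ZZ)$ congruent to $\operatorname{diag}(c^{-1},c)$ modulo $M$, and put $\langle c\rangle\Psi(g)=\Psi(\sigma_cg)$. For $(c,M)>1$ put $\langle c\rangle=0$. The Hecke operators
\[
T_u\Psi(g)=\frac1u\sum_{cd=u}\ \sum_{b\bmod d}(\langle c\rangle\Psi)\left(\begin{pmatrix}c&b\\0&d\end{pmatrix}g\right)\qquad(u\ge1)
\]
preserve the level \cite[\S3.3]{Shi}, commute with every $\mathcal D$, and preserve the condition $\int\Psi=0$. Summing over $b$ gives, for every $v\in\ZZ$,
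\begin{equation}\label{hecke}
\widehat{T_u\Psi}(v;uy)=\sum_{c\mid(u,v)}\frac1c\,\widehat{\langle c\rangle\Psi}(uv/c^2;c^2y).
\end{equation}
By M\"obius inversion,
\begin{equation}\label{inverse}
\widehat\Psi(uv;y)=\sum_{c\mid(u,v)}\frac{\mu(c)}c\,\big(T_{u/c}\langle c\rangle\Psi\big)^\wedge(v/c;cuy).
\end{equation}
We need one fact from spectral theory:
\begin{equation}\label{gap}
\|T_\ell\Psi\|_2\le2\ell^{-1/4}\|\Psi\|_2\qquad\text{if }\ell\nmid M\text{ and }\textstyle\int\Psi=0.
\end{equation}
On the cuspidal spectrum this is the exponent $1/4$ towards the Ramanujan conjecture \cite{GJ}, and on the continuous spectrum the bound is $2\ell^{-1/2}$. See also \cite{COU}.

\begin{lemma}\label{mixing}
If $\Psi$ has level $M$ and $\ell\nmid bM$, then
\[
\int\Psi(g_{b/\ell,1}g)\overline{\Psi(g)}\,dg=\Big|\int\Psi\Big|^2+O\big(\ell^{-1/2}\|\Psi\|_2^2\big).
\]
\end{lemma}
\begin{proof}
We may assume that $\int\Psi=0$. The $\ell^2+\ell$ primitive matrices $\sigma_c\left(\begin{smallmatrix}c&b'\\0&d\end{smallmatrix}\right)$ occurring in $T_{\ell^2}$ lie in one double coset of $\Gamma_1(M)$, and $T_{\ell^2}=T_\ell^2-\ell^{-1}\langle\ell\rangle$ \cite[\S3.3]{Shi}. Put $\Psi_1=\langle\ell\rangle^{-1}\Psi$. The integral $\int\Psi_1(\sigma g)\overline{\Psi(g)}\,dg$ is constant for $\sigma$ in this double coset, and $\sigma=\sigma_\ell\left(\begin{smallmatrix}\ell&b\\0&\ell\end{smallmatrix}\right)$ gives the integral in the lemma. The latter therefore equals
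\[
\frac1{\ell^2+\ell}\int\big(\ell^2T_\ell^2-(\ell+1)\langle\ell\rangle\big)\Psi_1\cdot\overline\Psi,
\]
and \eqref{gap} finishes the proof.
\end{proof}

Next we record the equidistribution of closed horocycles \cite{Sar}, with crude uniformity in the level.

\begin{lemma}\label{horocycle}
If $\Psi$ has level $M$ and $0<y\le1$, then
\[
\widehat\Psi(0;y)=\int\Psi+O\big(My^{1/10}\cS_1(\Psi)\big).
\]
\end{lemma}
\begin{proof}
We may assume that $\int\Psi=0$, $\cS_1(\Psi)\le1$ and $y\le M^{-10}$. Choose a prime $\ell\in(1/y,2/y]$, so that $\ell\nmid M$. By \eqref{hecke},
\[
\widehat\Psi(0;y)=\int_0^1T_\ell\Psi(g_{x,\ell y})\,dx+O(y).
\]
The points $g_{x,\ell y}$ lie in a fixed compact set, and $\cS_1(T_\ell\Psi)\le2$. If $|T_\ell\Psi|=\lambda$ at one of them, then $|T_\ell\Psi|\ge\lambda/2$ on a ball of radius $\gg\lambda$, whose image in the quotient has measure $\gg\lambda^3M^{-2}$. Hence \eqref{gap} gives $\lambda^5\ll M^2y^{1/2}$.
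\end{proof}

The following is a form of the Rankin--Selberg bound.

\begin{lemma}\label{rs}
If $\Psi$ has level $M$ and $\int\Psi=0$, then for $U\ge2$
\[
\sum_{u\le U}\|T_u\Psi\|_*^2\ll(MU)^\epsilon\cS_4(\Psi)^2.
\]
\end{lemma}
\begin{proof}
Each $\mathcal D\Psi$ has mean zero. So it suffices to show that $\sum_{u\le U}\|T_u\Psi\|_2^2\ll(MU)^\epsilon$ when $\cS_1(\Psi)\le1$. In that case $\cS_1(T_u\Psi)\le U$. Put $y=(MU)^{-100}$. Lemma \ref{horocycle}, applied to $|T_u\Psi|^2$ and to $T_u\Psi$, gives
\[
\|T_u\Psi\|_2^2=\sum_{v\ne0}|\widehat{T_u\Psi}(v;uy)|^2+O(1/U).
\]
By \eqref{hecke} and Cauchy's inequality,
\[
\sum_{u\le U}\|T_u\Psi\|_2^2\ll1+U^\epsilon\sum_{c\le U}\frac1{c^2}\sum_{h\ne0}\tau(h)\,|\widehat{\langle c\rangle\Psi}(h;c^2y)|^2.
\]
Write $y'=c^2y$. Along the curve $x\mapsto g_{x,y'}$, the operator $y'\partial_x$ is a fixed left-invariant vector field. Parseval's identity therefore gives
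\[
\sum_h(1+h^2y'^2)|\widehat{\langle c\rangle\Psi}(h;y')|^2\ll1.
\]
Since $\tau(h)\ll y^{-\epsilon}(1+h^2y'^2)$, the lemma follows.
\end{proof}

\subsection{Gowers norms on a horocycle}
For a bounded measurable function $b$ on $\TT$, put $\partial_sb(x)=b(x+s)\overline{b(x)}$ and
\[
\|b\|_{U^3}^8=\iint\Big|\int\partial_t\partial_sb(x)\,dx\Big|^2ds\,dt=\int\sum_k|\widehat{\partial_sb}(k)|^4\,ds.
\]
This is unchanged when $b(x)$ is replaced by $b(cx)$ for an integer $c\ge1$. The next lemma is standard; compare \cite{Gow,ET}.

\begin{lemma}\label{gowers}
\textup{(i)} We have $\|b\|_{U^3}\le\|b\|_2$.

\textup{(ii)} For bounded measurable $b_1,\dots,b_4$,
\[
\Big|\iint b_1(\zeta+\xi)b_2(\zeta-\xi)b_3(\zeta)b_4(\xi)\,d\zeta\,d\xi\Big|\le\|b_1\|_2\|b_2\|_2\|b_3\|_2\|b_4\|_{U^3}.
\]

\textup{(iii)} For finite subgroups $H_1,H_2$ of $\TT$,
\[
\|b\|_{U^3}^8\le\frac1{|H_1||H_2|}\sum_{s\in H_1}\sum_{t\in H_2}\Big|\int\partial_t\partial_sb(x)\,dx\Big|^2.
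\]
\end{lemma}
\begin{proof}
For (i), use $|\widehat{\partial_sb}(k)|\le\|b\|_2^2$ and $\int\|\partial_sb\|_2^2\,ds=\|b\|_2^4$.

Let $I$ be the integral in (ii). Cauchy's inequality in $\zeta+\xi$ gives
\[
|I|^2\le\|b_1\|_2^2\iiint\partial_{2s}b_2(x)\,\partial_sb_3(\zeta)\,\partial_{-s}b_4(\zeta-x)\,d\zeta\,dx\,ds.
\]
Cauchy's inequality in $(x,s)$ and Parseval's identity then give
\[
|I|^4\le\|b_1\|_2^4\|b_2\|_2^4\int\sum_k|\widehat{\partial_sb_3}(k)|^2|\widehat{\partial_{-s}b_4}(-k)|^2\,ds.
\]
The last integral is at most $\|b_3\|_{U^3}^4\|b_4\|_{U^3}^4$, and we apply (i) to $b_3$.

For (iii), the function $t\mapsto\int\partial_t\partial_sb=\sum_k|\widehat{\partial_sb}(k)|^2e(kt)$ has nonnegative Fourier coefficients, and so does the square of its modulus. The mean of this square over $\TT$ is thus at most its mean over $H_2$. Now argue in the same way with $s$.
\end{proof}

\begin{lemma}\label{compact}
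Let $\Psi$ have level $M$ and mean zero, let $0<y\le1$, and put $b(x)=\Psi(g_{x,y})$. Then $\|b\|_{U^3}\ll My^{1/360}\cS_1(\Psi)$.
\end{lemma}
\begin{proof}
Normalize so that $\cS_1(\Psi)\le1$, and put $P=y^{-1/45}$. If $P<M$, then $\|b\|_{U^3}\le1\le My^{1/360}$. Otherwise take distinct primes $\ell_1,\ell_2\in(P,4P]$, and use Lemma \ref{gowers}(iii) with $H_i=\ell_i^{-1}\ZZ/\ZZ$. The terms with $s=0$ or $t=0$ contribute $O(1/P)$.

For the other terms, write $\partial_s\Psi(g)=\Psi(g_{s,1}g)\overline{\Psi(g)}$. This has level $M\ell_1^2$, and $\partial_t\partial_s\Psi$ has level $M\ell_1^2\ell_2^2$. Two applications of Lemma \ref{mixing} give first $\int\partial_s\Psi\ll P^{-1/2}$ and then $\int\partial_t\partial_s\Psi\ll P^{-1/2}$. By Lemma \ref{horocycle},
\[
\int\partial_t\partial_sb(x)\,dx\ll P^{-1/2}+MP^4y^{1/10}\ll MP^{-1/2}.
\]
Thus $\|b\|_{U^3}^8\ll M^2/P$.
\end{proof}

Let $\Omega(Y,y)=\{x\in\TT:\hgt(g_{x,y})\ge Y\}$.

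\begin{lemma}\label{cusp}
Let $Y\ge2$ and $0<y\le1$. The set $\Omega=\Omega(Y,y)$ is empty if $Y>1/y$. In all cases
\[
|\Omega|\le2/Y,\qquad Y^{1/2}\|1_\Omega\|_{U^3}\ll y^{-\epsilon}(1/Y+yY)^{1/8}.
\]
\end{lemma}
\begin{proof}
If $x\in\Omega$, then $c^2y+(cx+d)^2/y\le1/Y$ for some integers $c\ge1$ and $d$. Put $C=(yY)^{-1/2}$ and $\omega=(y/Y)^{1/2}$. Then $c\le C$ and $|cx+d|\le\omega$. We may thus assume $Y\le1/y$, so that $\omega\le1/2$. Let $\kappa$ be the indicator function of $[-\omega,\omega]$ in $\TT$. Then
\[
1_\Omega(x)\le b(x):=\sum_{c\le C}\kappa(cx),\qquad\widehat b(h)=\sum_{c\mid h,\ c\le C}\widehat\kappa(h/c).
\]
In particular $|\Omega|\le\widehat b(0)\le2C\omega=2/Y$. By H\"older's inequality and the divisor bound,
\[
\sum_{h\ne0}|\widehat b(h)|^4\ll\sum_{c\le C}\sum_{k\ge1}(ck)^\epsilon\min(\omega,1/k)^4\ll y^{-\epsilon}C\omega^3=y^{1-\epsilon}Y^{-2}.
\]
Since $0\le\int\partial_t\partial_s1_\Omega\le|\Omega|$, we conclude that
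\[
\|1_\Omega\|_{U^3}^8\le|\Omega|\iiint\partial_t\partial_sb=|\Omega|\sum_h|\widehat b(h)|^4\ll y^{-\epsilon}Y^{-4}(1/Y+yY).\qedhere
\]
\end{proof}

Summing the bound for $|\Omega|$ dyadically, and noting that $\hgt(g_{x,y})\ll1$ for $1\le y\le4$, we obtain
\begin{equation}\label{meanheight}
\int_0^1\hgt(g_{x,y})\,dx\ll\log X\qquad(X^{-2}\le y\le4).
\end{equation}

\subsection{Completion of the proof}
We normalize so that $\cS_4(\Phi)\ll1$ and $\|\beta\|=\|\beta'\|=1$. Put
\[
L=\min\big(\Delta(\beta)^{-1/6},X^{10^{-4}}\big)\ge1.
\]
We must show that the sum in Lemma \ref{key} is $O(X^\epsilon M^4/L)$. Subtracting a constant from $\Phi$ does not change that sum, so we assume $\int\Phi=0$. By Lemma \ref{horocycle} we may then include the terms $n=n'$, at a cost of $O(MX^{-1/5})$.

\emph{Step 1: separating the factors.}
Put $u=n+n'$ and $v=n-n'$. For $1\le u\le2X$ and $v\in\ZZ$, formula \eqref{inverse} reads
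\[
\widehat\Phi(uv;X^{-2})=\sum_c\frac{\mu(c)}cB_c(u,v),
\]
where
\[
B_c(u,v)=\big(T_{u/c}\langle c\rangle\Phi\big)^\wedge(v/c;cu/X^2)
\]
if $c\mid(u,v)$, and $B_c(u,v)=0$ otherwise. Parseval's identity, \eqref{sobolev}, \eqref{meanheight} and Lemma \ref{rs} give $\sum_{u,v}|B_c(u,v)|^2\ll M^2X^\epsilon$. Hence
\[
\sum_{u,v}\Big|\sum_{c>L^2}\frac{\mu(c)}cB_c(u,v)\Big|^2\le\sum_{c>L^2}\frac1{c^2}\sum_{u,v}\tau(u)|B_c(u,v)|^2\ll\frac{M^2X^\epsilon}{L^2}.
\]
By Cauchy's inequality, the terms $c>L^2$ contribute $O(MX^\epsilon/L)$.

At the cost of a factor $\log^2X$, it now suffices to treat $B_c$ for one $c\le L^2$, with $u=ck$ restricted to a range $U\le k<2U$, $ck\le2X$. Call this contribution $I$. With $k$ running over this range, put
\[
y=\frac{c^2U}{X^2},\qquad\Psi_k(g)=(T_k\langle c\rangle\Phi)(g\,g_{0,k/U}),\qquad\Psi^\zeta=\sum_ke(ck\zeta)\Psi_k.
\]
Then $X^{-2}\le y\le2L^2/X$, and $B_c(ck,v)=\int_0^1\Psi_k(g_{c\xi,y})e(-v\xi)\,d\xi$ for every $v$. Therefore
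\begin{equation}\label{I}
I=\iint_{\TT^2}\widehat\beta(\zeta+\xi)\,\widehat{\beta'}(\zeta-\xi)\,\Psi^\zeta(g_{c\xi,y})\,d\zeta\,d\xi.
\end{equation}
Each $\Psi^\zeta$ has level $M$ and mean zero. Put $\lambda(\zeta)=\|\Psi^\zeta\|_*$. Right translation by $g_{0,k/U}$ changes $\|\cdot\|_*$ by a bounded factor, so Lemma \ref{rs} gives
\begin{equation}\label{lambda}
\int_0^1\lambda(\zeta)^2\,d\zeta=\sum_k\|\Psi_k\|_*^2\ll X^\epsilon.
\end{equation}

\emph{Step 2: decomposing $\Psi^\zeta$.}
Let $\kappa$ be a smooth probability density on $G$, with $\kappa$ and its first derivatives $O(L^4)$, supported within distance $c_0/L$ of the identity. We take the constant $c_0$ so small that $\hgt(gh)\le2\hgt(g)$ for $h$ in the support. For $w\in\Gamma_1(M)\backslash G$ define
\[
K_w(g)=\operatorname{vol}(\Gamma_1(M)\backslash G)\sum_{\sigma\in\Gamma_1(M)}\kappa(g^{-1}\sigma w)-1.
\]
This has level $M$ and mean zero, and $\cS_1(K_w)\ll M^2L^4\hgt(w)$. By unfolding,
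\[
\int\Psi^\zeta(w)K_w(g)\,dw=\int_G\Psi^\zeta(gh)\kappa(h)\,dh.
\]
By \eqref{sobolev}, the right side is $\Psi^\zeta(g)+O(M\lambda(\zeta)\hgt(g)^{1/2}/L)$.

Put $Y_0=4L^8$, and consider the part of the left side with $\hgt(w)>Y_0$. The constant $-1$ in $K_w$ contributes $O(\lambda(\zeta)Y_0^{-1/2})$ by Cauchy's inequality. The rest contributes $O(M\lambda(\zeta)\hgt(g)^{1/2})$, and vanishes unless $\hgt(g)\ge Y_0/2$. Consequently
\begin{multline}\label{decomp}
\Psi^\zeta(g)=\int_{\hgt(w)\le Y_0}\Psi^\zeta(w)K_w(g)\,dw\\
+O\Big(M\lambda(\zeta)\Big(\frac{\hgt(g)^{1/2}}L+\sum_YY^{1/2}1_{\hgt(g)\ge Y}\Big)\Big),
\end{multline}
where $Y$ runs over the numbers $2^jL^8$ with $j\ge1$. For $g=g_{c\xi,y}$, only the $O(\log X)$ values $Y\le1/y$ occur. We insert \eqref{decomp} into \eqref{I}, taking absolute values in the error terms.

\emph{Step 3: the compact part.}
For $\hgt(w)\le Y_0$ we have $\Psi^\zeta(w)\ll MY_0^{1/2}\lambda(\zeta)$. Apply Lemma \ref{gowers}(ii) for each $w$, together with Lemma \ref{compact} and \eqref{lambda}. The integral in \eqref{decomp} contributes
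\[
\ll X^\epsilon MY_0^{1/2}\cdot My^{1/360}\cdot M^2L^4Y_0\ll X^\epsilon M^4L^{17}X^{-1/360}\ll X^\epsilon M^4/L,
\]
because $L\le X^{10^{-4}}$. The term with $\hgt(g)^{1/2}/L$ contributes $O(X^\epsilon M/L)$, by Lemma \ref{gowers}(i), (ii) and \eqref{meanheight}.

\emph{Step 4: the cusp.}
If $Y\le1/(yL^8)$, then $(1/Y+yY)^{1/8}\ll1/L$. By Lemmas \ref{gowers}(ii) and \ref{cusp}, such a $Y$ contributes $O(X^\epsilon M/L)$.

If $Y>1/(yL^8)$, we bound $\widehat\beta$ by its supremum $X^{1/2}\Delta(\beta)$ and use Cauchy's inequality in $\zeta$. Such a $Y$ contributes
\[
\ll X^{1/2+\epsilon}\Delta(\beta)\,MY^{1/2}|\Omega(Y,y)|\ll X^\epsilon M\Delta(\beta)(XyL^8)^{1/2}\ll X^\epsilon M\Delta(\beta)L^5.
\]
This is $O(X^\epsilon M/L)$, since $\Delta(\beta)\le L^{-6}$. Hence $I\ll X^\epsilon M^4/L$, and Lemma \ref{key} is proved.\qed

\begin{thebibliography}{99}
\bibitem{ABL} E. Assing, V. Blomer and J. Li, \emph{Uniform Titchmarsh divisor problems}, Adv. Math. 393 (2021), 108076.
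\bibitem{BH} V. Blomer and G. Harcos, \emph{The spectral decomposition of shifted convolution sums}, Duke Math. J. 144 (2008), 321--339.
\bibitem{BFI} E. Bombieri, J. Friedlander and H. Iwaniec, \emph{Primes in arithmetic progressions to large moduli}, Acta Math. 156 (1986), 203--251.
\bibitem{COU} L. Clozel, H. Oh and E. Ullmo, \emph{Hecke operators and equidistribution of Hecke points}, Invent. Math. 144 (2001), 327--351.
\bibitem{Dav} H. Davenport, \emph{Multiplicative Number Theory}, 3rd ed., Springer, 2000.
\bibitem{Dra} S. Drappeau, \emph{Sums of Kloosterman sums in arithmetic progressions, and the error term in the dispersion method}, Proc. Lond. Math. Soc. 114 (2017), 684--732.
\bibitem{ET} T. Eisner and T. Tao, \emph{Large values of the Gowers--Host--Kra seminorms}, J. Anal. Math. 117 (2012), 133--186.
\bibitem{Fou} \'E. Fouvry, \emph{Sur le probl\`eme des diviseurs de Titchmarsh}, J. Reine Angew. Math. 357 (1985), 51--76.
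\bibitem{GJ} S. Gelbart and H. Jacquet, \emph{A relation between automorphic representations of $GL(2)$ and $GL(3)$}, Ann. Sci. \'Ecole Norm. Sup. 11 (1978), 471--542.
\bibitem{Gow} W. T. Gowers, \emph{A new proof of Szemer\'edi's theorem for arithmetic progressions of length four}, Geom. Funct. Anal. 8 (1998), 529--551.
\bibitem{GP} B. Green and S. Peluse, \emph{Sums of four squares of primes}, arXiv:2612.18845.
\bibitem{HB} D. R. Heath-Brown, \emph{The square sieve and consecutive square-free numbers}, Math. Ann. 266 (1984), 251--259.
\bibitem{Li} J. Li, \emph{A binary quadratic Titchmarsh divisor problem}, arXiv:1808.00837.
\bibitem{Lin} Yu. V. Linnik, \emph{The Dispersion Method in Binary Additive Problems}, Amer. Math. Soc., 1963.
\bibitem{Mot} Y. Motohashi, \emph{The binary additive divisor problem}, Ann. Sci. \'Ecole Norm. Sup. 27 (1994), 529--572.
\bibitem{PP} S. Peluse and S. Prendiville, \emph{Quantitative bounds in the nonlinear Roth theorem}, Invent. Math. 238 (2024), 865--903.
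\bibitem{Pla} V. A. Plaksin, \emph{An asymptotic formula for the number of solutions of a nonlinear equation with prime numbers}, Math. USSR-Izv. 18 (1982), 275--348.
\bibitem{Sar} P. Sarnak, \emph{Asymptotic behavior of periodic orbits of the horocycle flow and Eisenstein series}, Comm. Pure Appl. Math. 34 (1981), 719--739.
\bibitem{Shi} G. Shimura, \emph{Introduction to the Arithmetic Theory of Automorphic Functions}, Princeton Univ. Press, 1971.
\bibitem{Sun} Y.-C. Sun, \emph{Lagrange's four-square theorem with two prime and two almost prime variables}, arXiv:2612.17112.
\bibitem{Tit} E. C. Titchmarsh, \emph{A divisor problem}, Rend. Circ. Mat. Palermo 54 (1930), 414--429.
\bibitem{Ven} A. Venkatesh, \emph{Sparse equidistribution problems, period bounds and subconvexity}, Ann. of Math. 172 (2010), 989--1094.
\end{thebibliography}
\end{document}
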